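\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{defin}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\md}{\mathbb M^{[d]}}
\newcommand{\pd}{\mathbb P^d}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\an}{^{\rm an}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ind}{ind}

\title{Oka--Cartan theory for non-commutative holomorphic functions}
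\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Much of global function theory in $\C^d$ rests on three theorems. A function
holomorphic near a polynomially convex set is a limit of polynomials
(Oka--Weil). Additive Cousin problems can be solved on pseudoconvex domains
(Oka). A function on a closed submanifold of such a domain extends to the
whole domain (Cartan). We prove all three for functions of non-commuting
matrices. The only convexity we assume is the classical one, imposed on
matrices of each size separately.

Write $\M_n^d$ for the $d$-tuples of $n$-by-$n$ complex matrices, $\md$ for the
disjoint union of these spaces, and $\pd$ for the free algebra on
$x^1,\dots,x^d$. The $n$th \emph{level} of a set $U\subseteq\md$ is
$U_n=U\cap\M_n^d$.

\begin{defin}
A set $U\subseteq\md$ is \emph{full} if its levels are open and invariant
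under simultaneous similarity, and
\[
\begin{pmatrix}X&Z\\0&Y\end{pmatrix}\in U
\quad\Longleftrightarrow\quad X\in U\ \text{ and }\ Y\in U .
\]
A full set is \emph{Stein} if each of its levels is pseudoconvex.
\end{defin}

For example, if $\delta$ is a matrix over $\pd$ and
$G_\delta=\{X:\|\delta(X)\|<1\}$, then the set $\widetilde G_\delta$ of tuples
similar to a point of $G_\delta$ is full.

\begin{defin}
For a full set $U$, let $\cO(U)$ be the algebra of functions $f$ that map each
$U_n$ holomorphically into $\M_n$ and satisfy
$f(X\oplus Y)=f(X)\oplus f(Y)$ and $f(T^{-1}XT)=T^{-1}f(X)T$. It is a
Fr\'echet algebra under locally uniform convergence on each level.
\end{defin}

Such functions were introduced by Taylor \cite{tay72,tay73}, whose program was
pursued for algebras with a polynomial identity by Luminet \cite{lum}. They
reappeared in Voiculescu's work on free probability \cite{voi}.
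Kaliuzhnyi-Verbovetskyi and Vinnikov \cite{kvv} developed their calculus, and
Klep, Vinnikov and Vol\v ci\v c \cite{klvv} their local theory, including
Hermite interpolation by polynomials at finitely many points.

The global theory began with Agler and McCarthy. In \cite{amglobal} they
proved that a bounded function on $G_\delta$ has a realization formula, and
deduced an Oka--Weil theorem for sets that are compact in the \emph{free
topology}, the one generated by the sets $G_\delta$. In \cite{ampick} they
solved the Pick problem on $G_\delta$, and showed that a bounded function on a
variety in $G_\delta$ extends with the same norm. Ball, Marx and Vinnikov
\cite{bmv} generalized these results, and \cite{ssss} describes the present
state of the bounded theory. (The extension theorem that bears Cartan's name
in \cite{pas26} concerns matrix convex functions, and is of a different kind.)

All of this depends on a bound that is uniform in the size of the matrices,
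and that is a serious restriction. Pascoe \cite{pas20} found an entire
function that is locally bounded in the free topology and yet unbounded on the
row ball. Augat, Balasubramanian and McCullough \cite{abm} showed that a
freely compact set that is closed under direct sums lies in the hull of a
single point. As far as we know, no approximation theorem has been available
for general polynomially convex sets, and no solution of Cousin's problem.

Call $K\subset\md$ \emph{compact} if it is a finite union of compact subsets
of levels. Let $\|p\|_K=\max_K\|p(X)\|$, write $\spr$ for the spectral radius,
and put
\[
\widehat K=\{X\in\md:\ \spr p(X)\le\|p\|_K\ \text{ for all }p\in\pd\}.
\]

\begin{theorem}\label{thmow}
Let $K$ be compact, and let $U$ be a full set containing $\widehat K$. Then
every $f\in\cO(U)$ is a uniform limit on $K$ of free polynomials.
\end{theorem}

Runge pairs can be described completely.

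\begin{theorem}\label{thmrunge}
Let $U\subseteq U'$ be Stein full sets. Then $\cO(U')$ is dense in $\cO(U)$ if
and only if $U_n$ is Runge in $U'_n$ for every $n$. The free polynomials are
dense in $\cO(U)$ if and only if every $U_n$ is Runge in $\M_n^d$.
\end{theorem}

We prove these two theorems in Section~\ref{secapprox}.

The full sets are the basis of a topology on $\md$, and in this topology the
algebras $\cO(U)$ form a sheaf $\cO$. If $B$ is a finite dimensional algebra
and $b\in B^d$, we say that $b$ \emph{lies in} a subset of $\md$ if the tuple
$L_b$ of left multiplications on $B$ does.

\begin{defin}
A subset $V$ of a full set $U$ is a \emph{subvariety} if each point of $U$ has
a full neighborhood $\om$ in which $V$ is the common zero set of a subset of
$\cO(\om)$. It is a \emph{submanifold} if, in addition, the following holds.
Whenever $\n$ is a nilpotent ideal in a finite dimensional algebra $B$, and
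$b\in B^d$ has its image in $(B/\n)^d$ lying in $V$, some $b'\equiv b$ modulo
$\n$ lies in $V$.
\end{defin}

This is the smoothness condition of Cuntz and Quillen \cite{cq}, tested on
finite dimensional algebras. It holds for the zero set of a submersion
(Example~\ref{exsub}). Let $\cI_V\subseteq\cO$ be the sheaf of functions that
vanish on $V$. Our central result is the analogue of Cartan's Theorem~B.

\begin{theorem}\label{thmB}
Let $U$ be a Stein full set and $V$ a submanifold of $U$, possibly empty. Then
\[
H^q(U,\cI_V)=0\qquad\text{for all }q\ge1 .
\]
In particular $H^q(U,\cO)=0$. So if $U$ is the union of full sets $U_\alpha$,
and $f_{\alpha\beta}\in\cO(U_\alpha\cap U_\beta)$ satisfy
$f_{\alpha\beta}+f_{\beta\gamma}=f_{\alpha\gamma}$, then
$f_{\alpha\beta}=f_\alpha-f_\beta$ for some $f_\alpha\in\cO(U_\alpha)$.
\end{theorem}

Say that a function on a subvariety $V$ is \emph{holomorphic} if each point of
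$V$ has a full neighborhood $\om$ such that the function agrees on $V\cap\om$
with an element of $\cO(\om)$.

\begin{theorem}\label{thmext}
Every holomorphic function on a submanifold of a Stein full set $U$ extends to
an element of $\cO(U)$.
\end{theorem}

We prove Theorems~\ref{thmB} and~\ref{thmext} in Section~\ref{secB}. The
functions they produce are holomorphic on each level; we make no claim about
bounds that are uniform in the level.

Cartan's classical theorem allows singular varieties, and so does the bounded
extension theorem of \cite{ampick}. Here smoothness cannot be omitted.

\begin{theorem}\label{thmcounter}
There are a set $V\subset\M^{[2]}$, defined by polynomial equations, and a
holomorphic function $f$ on $V$ that has no extension in $\cO(\M^{[2]})$.
Moreover, each point of $V$ lies in a set $G_\delta$ to which $f$ has a
bounded holomorphic extension.
\end{theorem}

Thus the extension theorem of \cite{ampick} has no unbounded counterpart. This
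is proved in Section~\ref{secex}.

The classical theorems can be applied on each level, but the resulting
functions involve traces and do not respect direct sums. We get around this
with Kemer's theory of polynomial identities \cite{kem,akk}. It filters the
free algebra, modulo the identities of $\M_n$, by layers that are finitely
generated modules over rings of traces; for this point of view see Procesi
\cite{pro16}. We recall what we need in Section~\ref{secpi}. The main work is
in Section~\ref{seccoh}, where we show that the corresponding layers of $\cO$
and $\cI_V$ are ordinary coherent analytic sheaves.

\section{Background material}

Algebras and homomorphisms are unital. The zero algebra is allowed, and a
tuple in it lies in every set. We use the standard facts about coherent
sheaves and Stein spaces in \cite{gr,hor} without further reference.

A tuple $X\in\M_n^d$ makes $\C^n$ into a $\pd$-module, so we may speak of
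simple tuples and of composition factors. A tuple belongs to a full set if and
only if its composition factors do. Put $I_X=\{p\in\pd:p(X)=0\}$. A nil ideal
in a finite dimensional algebra annihilates every simple module, so
\begin{equation}\label{eqnil}
\parbox{.82\textwidth}{\emph{if $z(Y)$ is nilpotent for every $z\in I_X$, then
every composition factor of $Y$ is a composition factor of $X$.}}
\end{equation}

The first two lemmas are known in various forms \cite{ampick,kvv,klvv}.

\begin{lemma}\label{lempoly}
If $f\in\cO(U)$ and $X\in U$, then $f(X)=p(X)$ for some $p\in\pd$.
\end{lemma}

\begin{proof}
If $XT=TY$ with $X,Y\in U$, conjugating $X\oplus Y$ by
$\left(\begin{smallmatrix}I&T\\0&I\end{smallmatrix}\right)$ shows that
$f(X)T=Tf(Y)$. As $U$ is full, $f(X)$ therefore preserves every invariant
subspace of $X$. Apply this to the direct sum of $n$ copies of $X\in U_n$, and
to the invariant subspace generated by the vector $(e_1,\dots,e_n)$.
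\end{proof}

By taking direct sums, one polynomial serves for any finite set of points. If
$b\in B^d$ lies in $U$, define $f(b)=p(b)$, where $p(L_b)=f(L_b)$. Then
$f(b)=f(L_b)1$ depends holomorphically on $b$, and $f$ commutes with
homomorphisms of finite dimensional algebras.

\begin{lemma}\label{lemjet}
Let $A$ be a finite dimensional algebra, let $a\in A^d$ lie in $U$, and let
$D$ be a finite dimensional quotient of the ring of holomorphic germs on $A^d$
at $a$. Let $\hat a\in(A\otimes D)^d$ be the class of the identity map of
$A^d$. Then $f(\hat a)$ is the class of the germ of $f|_{A^d}$ at $a$.
\end{lemma}

\begin{proof}
We may assume that $D$ is the ring of jets of order less than $l$. A jet is
determined by its restrictions to lines, so it suffices to show that
$f(a+\ep v)$, computed in $A\otimes\C[\ep]/(\ep^l)$, is the Taylor polynomial
of $\ep\mapsto f(a+\ep v)$. Replace $\ep^l$ by $\prod_{j=1}^l(\ep-\lambda_j)$.
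The value of $f$ depends continuously on $\lambda$. For small distinct
$\lambda_j$ it is the Lagrange interpolant at these nodes. Let $\lambda\to0$.
\end{proof}

Let $Q_t$ be the affine quotient of $\M_t^d$ by similarity. Its points are the
similarity classes of semisimple tuples, and its coordinate ring is generated
by finitely many of the functions $\tau_z=\tr z$, $z\in\pd$ \cite{pro76}. For
a full set $U$, the image $Q_t(U)$ of $U_t$ is open. The holomorphic functions
on it are the invariant holomorphic functions on $U_t$, and it is a Stein
space if $U_t$ is pseudoconvex. The same facts hold for any linear action of a
reductive group and any saturated open set \cite{luna,snow}.

\begin{lemma}\label{lembasis}
If $K$ is compact and $U\supseteq\widehat K$ is full, there is a Stein full
set $U'$, with $\widehat K\subseteq U'\subseteq U$, such that each $U'_n$ is
Runge in $\M_n^d$. In particular, the Stein full sets form a basis for our
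topology.
\end{lemma}

\begin{proof}
We construct a sequence of polynomials $p$, with $\|p\|_K<1$, that tends to
zero locally uniformly on each level. Then $\varphi=\sup_p\spr p$ is
continuous and plurisubharmonic on each level, so $U'=\{\varphi<1\}$ is a full
set with pseudoconvex Runge levels, and it contains $\widehat K$. We must
arrange that $\{\varphi\le1\}\subseteq U$.

Begin with the polynomials $w/(\rho|w|)^{|w|}$, where $w$ runs over the
non-empty words and $\rho>\max_j\|x^j\|_K$. These already make the image of
$\{\varphi\le1\}$ compact in every $Q_k$. Suppose $K$ lies in the first $n$
levels. Each $Y\notin U$ satisfies $\|p\|_K<1<\spr p(Y)$ for some $p$. By
compactness, adding finitely many such $p$ makes $\{\varphi\le1\}\subseteq U$
on the first $n$ levels.

Now let $k>n$, and suppose the inclusion holds on the levels below $k$. Then
the compact set of points of $Q_k\setminus Q_k(U)$ with $\varphi\le1$ consists
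of simple tuples. At such a tuple $Y$, the polynomials that vanish on all
levels below $k$ take values filling an ideal of $\M_k$. This ideal is not
zero, because $\M_k$ does not satisfy all the polynomial identities of
$\M_{k-1}$. So one of these polynomials equals $2I$ at $Y$. Add finitely many
of them to get the inclusion on level $k$, and continue.

For the last assertion take $K=\{X\}$, and use \eqref{eqnil}.
\end{proof}

\begin{lemma}\label{lemaway}
Let $f$ be holomorphic on a subvariety $V$ of $U$. Then every point $X$ of
$U$, whether or not it is in $V$, has a full neighborhood $\om$ such that $f$
agrees on $V\cap\om$ with an element of $\cO(\om)$.
\end{lemma}

\begin{proof}
We may assume that $X=X'\oplus X''$ is semisimple, where $X'\in V$ and no
factor of $X''$ is in $V$. On a full neighborhood of $X$ there is a function
$q$ that vanishes on $V$ and has $q(X)=0\oplus I$. Consider the full subset on
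which the spectrum of $q(Y)$ misses the circle $|\lambda|=\frac12$. Let $P(Y)$
be the Riesz projection for the inside of this circle, and let $Y^\flat$ be
the tuple $P(Y)Y^jP(Y)$ acting on the range of $P(Y)$.

Let $g\in\cO(\om')$ extend $f$ near $X'$. The set
$\om=\{Y:Y^\flat\in\om'\}$ is full and contains $X$, and $g(Y^\flat)P(Y)$
belongs to $\cO(\om)$. On $V$ we have $P=I$, so this function extends $f$.
\end{proof}

\section{Polynomial identities}\label{secpi}

Let $\F\supset\pd$ be the free algebra on countably many variables. A
\emph{T-ideal} is an ideal of $\F$ invariant under all endomorphisms. Every
T-ideal is generated, as a T-ideal, by its multilinear elements. Let $\Id(A)$
be the T-ideal of identities of an algebra $A$. Call a T-ideal $\Gamma$
\emph{admissible} if it contains $\Id(\M_n)$ for some $n$, and put
\[
V_\Gamma=\{X\in\md:\ p(X)=0\text{ for all }p\in\Gamma\cap\pd\}.
\]
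If $\Gamma=\Id(\M_n)$, then $V_\Gamma$ contains the first $n$ levels.

We shall use Kemer's representability theorem \cite{kem,akk}.

\begin{theorem}\label{thmkemer}
Every admissible $\Gamma\ne\F$ is $\Id(A)$ for some finite dimensional algebra
$A$.
\end{theorem}

The theorem is usually stated for T-ideals that contain a Capelli polynomial,
as $\Id(\M_n)$ does, and for algebras without unit. Since $\Gamma$ is
preserved when variables are set equal to $1$, a unit can be adjoined to $A$.

Write a finite dimensional algebra $A\neq0$ as $S\oplus J$, where $S$ is a
semisimple subalgebra and $J$ is the radical. Its \emph{index} is the pair
$(t,s)$, where $t=\dim S$ and $J^s\ne0=J^{s+1}$. Order indices
lexicographically; this is a well-ordering. Call $A$ \emph{basic} if $\Id(A)$
is not a finite intersection of ideals $\Id(A')$ with $\ind A'<\ind A$.

Let $\cK(t,s,\mu)$, for $\mu\ge1$, be the set of multilinear polynomials that
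are alternating in each of $\mu$ sets of $t$ variables and in each of $s$ sets
of $t+1$ variables, these sets being disjoint. Further variables are allowed.
We list one of the sets of size $t$ first.

The next lemma is the unital form of Kemer's lemmas. The proof follows
\cite{akk}, and we include it because the unit matters to us.

\begin{lemma}\label{lemkemer}
(i) If $\ind A=(t',s')<(t,s)$ and $\mu>s'$, then $\cK(t,s,\mu)$ vanishes on
$A$.

(ii) Let $\ind A=(t,s)$ and $\kappa\in\cK(t,s,\mu)$. For $z,u_1,u_2,\ldots\in
A$,
\[
\sum_{l=1}^t\kappa(u_1,\dots,zu_l,\dots)=\tr(L_z|_{A/J})\,\kappa(u_1,u_2,\dots).
\]

(iii) If $A$ is basic and $\ind A\ge(t,s)$, then $\cK(t,s,\mu)$ does not
vanish on $A$.
\end{lemma}

\begin{proof}
Evaluate on elements of $S\cup J$. In a non-zero value, each alternating set
with more than $\dim S$ variables must receive an element of $J$. This gives
(i). In (ii), the $s$ large sets use up $s$ elements of $J$. So $\kappa$, as a
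function of $u_1,\dots,u_t$, is an alternating $t$-linear map on the
$t$-dimensional space $A/J$, and the formula follows.

In (iii) it suffices to treat $\ind A=(t,s)$, for every $\mu$. Let
$S_1,\dots,S_q$ be the simple summands of $S$, with units $e_1,\dots,e_q$.
Consider the algebras $(1-e_i)A(1-e_i)$, if $q>1$. If $s\ge1$, consider also
the quotient of the free product $S*\C\langle y_1,\dots,y_{s-1}\rangle$ by the
values of $\Id(A)$ and by the $s$th power of the ideal generated by the $y$'s.
All these algebras satisfy $\Id(A)$ and have smaller index. So some
multilinear $\phi(\xi_1,\xi_2,\dots)$ vanishes on them but not on $A$. The
values of $\Id(A)$ in the free product generate an ideal graded by degree in
$y$. Therefore
\begin{equation}\label{eqK}
\phi(u)=0\quad\text{if all $u_l\in S\cup J$ and fewer than $s$ of them are in $J$.}
\end{equation}

Choose a non-zero value $\phi(b)$ in which $b_1,\dots,b_s$ each lie in some
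$eJe'$, with $e,e'$ diagonal matrix units of $S$, and the other $b_l$ are
matrix units. Call $b_l$ a \emph{bridge} if it lies in $e_iJe_j$ with
$i\ne j$. If $q>1$, then $\phi$ vanishes on each $(1-e_i)A(1-e_i)$, so a
non-zero monomial of $\phi(b)$ passes through every $S_i$. Hence every $S_i$
is an end of some bridge.

For $1\le r\le s+\mu$ take a set $Y_r$ of $t$ new variables, one for each
matrix unit of $S$, and give them these matrix units as values. Let $w_i$ be
the product of all the new variables belonging to $S_i$, each flanked by two
further new variables. Fix a diagonal matrix unit $e_{\gamma\gamma}$ of $S_i$,
and give the flanks of $e_{\alpha\beta}$ the values $e_{\gamma\alpha}$ and
$e_{\beta\gamma}$. Then $w_i$ has the value $e_{\gamma\gamma}$. If $q>1$,
attach each $w_i$ to the left or right of a variable $\xi_l$ whose value is a
bridge, choosing $\gamma$ so that the value is unchanged. If $q=1$, multiply
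$\phi$ on the left by $w_1$, choosing $\gamma$ so that the value stays
non-zero.

Now antisymmetrize in $Y_r\cup\{\xi_r\}$ for $r\le s$, and in $Y_r$ for $r>s$.
The result lies in $\cK(t,s,\mu)$. We claim that only the identity permutation
contributes to its value. A permutation that puts a bridge, or the wrong
matrix unit, between two flanks contributes zero. Any other non-trivial
permutation replaces some $b_r\in J$ that is not a bridge by an element of
$S$. As the $w_i$ are attached only to bridges, or outside $\phi$, the
contribution vanishes by \eqref{eqK}.
\end{proof}

By Theorem~\ref{thmkemer} and well-ordering, an admissible $\Gamma\ne\F$ is
the intersection of the ideals $\Id(A)$ over a finite family of basic
algebras. Let $\ind\Gamma=(t,s)$ be the largest index in the family. By (i)
and (iii), this is the largest index of any basic algebra that satisfies
$\Gamma$. Put $\ind\F=-\infty$.

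Choose $\mu$ so large that $\cK=\cK(t,s,\mu)$ vanishes on the members of the
family with index less than $(t,s)$. Let $\Gamma'$ be the T-ideal generated by
$\Gamma$ and $\cK$. By (iii),
\begin{equation}\label{eqdown}
\ind\Gamma'<\ind\Gamma .
\end{equation}
The \emph{layer}
\[
M=(\Gamma'\cap\pd)/(\Gamma\cap\pd)
\]
is spanned by the values $\kappa(u)$ with $\kappa\in\cK$ and $u_l\in\pd$. An
element of $M$ is determined by the functions it defines on the members of the
family with index exactly $(t,s)$. Call these $A_1,\dots,A_r$.

\section{The layers are coherent}\label{seccoh}

Keep the notation just introduced. Write $Q$ for $Q_t$, $\cC$ for its
coordinate ring, and $\m_y$ for the ideal of a point $y\in Q$. A finitely
generated $\cC$-module $N$ gives a coherent analytic sheaf $N\an$ on $Q$. This
functor is exact, and $N/\m_y^kN=N\an_y/\m_y^kN\an_y$.

Let $E$ be the disjoint union of the spaces $A_j^d$, where
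$A_j=S_j\oplus J_j$. Define $\pi:E\to Q$ by sending $a\in A_j^d$ to the class
of $L_a$ acting on $A_j/J_j$. Then $a$ lies in a full set $\om$ if and only if
$\pi(a)\in Q(\om)$. Let $R$ be the algebra of polynomial maps on $E$ that take
each $A_j^d$ into $A_j$. It is a $\cC$-algebra by means of $\pi$, and
restriction to $E$ embeds $M$ in $R$. By Lemma~\ref{lemkemer}(ii), we have on
$E$
\begin{equation}\label{eqtrace}
\tau_z\,\kappa(u_1,u_2,\dots)=\sum_{l=1}^t\kappa(u_1,\dots,zu_l,\dots),
\qquad\kappa\in\cK .
\end{equation}
This holds for polynomials $z,u_l$, and equally for $z,u_l\in\cO(\om)$. In
particular, $M$ is a $\cC$-submodule of $R$. If $\chi_z\in\cC[\lambda]$ is the
characteristic polynomial of $z\in\pd$ on $\M_t^d$, then $\chi_z(z)$ takes
values in the radicals $J_j$, so
\begin{equation}\label{eqch}
\chi_z(z)^{s+1}=0\quad\text{in }R .
\end{equation}

Call a map \emph{tame} if, on each $A_j^d$, it commutes with conjugation by
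the units of $S_j$ and is a polynomial of degree at most $s$ in the
$J_j^d$-component. Let $N\subseteq R$ be the module of tame polynomial maps.
It contains the restriction of every free polynomial, so $M\subseteq N$. The
averaging argument in the next proof is that of Schwarz \cite{sch}.

\begin{lemma}\label{lemcov}
(i) $N$ is a finitely generated $\cC$-module and a direct summand of $R$.

(ii) Regard $\sigma\in N\an_y$ as a map defined near $\pi^{-1}(y)$. If its
germ at each point of $\pi^{-1}(y)$ is a holomorphic combination of elements
of $\m_y^kR$, then $\sigma\in\m_y^kN\an_y$.

(iii) For $g\in\cO(\om)$ there is a unique section $[g]$ of $N\an$ over
$Q(\om)$ that equals $g$ on $\pi^{-1}(Q(\om))$.
\end{lemma}

\begin{proof}
We may treat each $A=A_j$ separately. Let $G$ be the reductive group of units
of $S$. A tame map is a $G$-equivariant map from $S^d$ into a fixed finite
dimensional $G$-module.

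(i) The polynomial maps of this kind form a finitely generated module over
$\C[S^d]^G$. This ring is finite over $\cC$ by Hilbert's criterion, since
$\pi(a)=\pi(0)$ only if $a\in S^d$ is nilpotent. Truncating the degree in
$J^d$ and averaging over a maximal compact subgroup $G_0$ of $G$ gives a
$\cC$-linear projection of $R$ onto $N$.

(ii) We may assume that $\sigma\in N$. Analytic local rings are faithfully
flat over algebraic ones, so $\sigma\in\m_y^kR$. Now apply the projection.

(iii) Uniqueness follows from (ii) and Krull's intersection theorem, so it
suffices to construct $[g]$ near a point $y$. The map $g$ commutes with
automorphisms of $A$. For $a\in S^d$, evaluate $g$ at $a+y$ in the quotient of
$S*\C\langle y_1,\dots,y_d\rangle$ by the $(s+1)$st power of the ideal
generated by the $y$'s, and then specialize these variables to elements of
$J$. This shows that $g$ is tame.

Let $\Omega\subseteq S^d$ be the inverse image of a small polydisk about $y$.
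It is a polynomial polyhedron, so on $\Omega$ the map $g$ is a limit of
polynomial maps, and by averaging it is a limit of elements of $N$. Let $n_i$
be generators of $N$. Finitely generated submodules of sections over a Stein
space are closed, so $g=\sum\phi_in_i$ with $\phi_i$ holomorphic on $\Omega$.
Averaging over $G_0$ makes the $\phi_i$ invariant. They are then holomorphic
functions on the quotient of $S^d$ by $G$. That quotient is finite over $Q$,
so near $y$ they are $\cO_Q$-combinations of polynomial invariants.
\end{proof}

For $y\in Q$ and $k\ge1$, let $B_{y,k}$ be the image of $\pd$ in $R/\m_y^kR$,
and let $b_{y,k}$ be the image of the tuple of variables.

\begin{lemma}\label{lemtest}
The algebra $B_{y,k}$ is finite dimensional and satisfies $\Gamma$. Every
composition factor of $b_{y,k}$ is a composition factor of $y$. If
$y\in Q(\om)$, $g\in\cO(\om)$ and $g(b_{y,k})=0$, then
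$[g]_y\in\m_y^kN\an_y$.
\end{lemma}

\begin{proof}
The algebra lies in the image of $N/\m_y^kN$, and $R$ satisfies $\Gamma$. If
$z\in I_y$, then $\chi_z\equiv\lambda^t$ modulo $\m_y$, so $z(b_{y,k})$ is
nilpotent by \eqref{eqch}. Now use \eqref{eqnil}.

For the last assertion, let $a\in A_j^d$ with $\pi(a)=y$. Let $D$ be the ring
of germs at $a$, modulo $\m_y^k$ and the $l$th power of the maximal ideal. The
natural homomorphism $B_{y,k}\to A_j\otimes D$ takes $b_{y,k}$ to $\hat a$. By
Lemma~\ref{lemjet}, the germ of $g$ vanishes in $A_j\otimes D$. As $l$ is
arbitrary, Krull's theorem shows that Lemma~\ref{lemcov}(ii) applies.
\end{proof}

We next evaluate sections of $M\an$ at matrices of arbitrary size. For
$X\in\md$, let $Z_X$ be the finite set of points of $Q$ all of whose
composition factors occur in $X$. If $X\in\om$, then $Z_X\subseteq Q(\om)$. By
\eqref{eqnil},
\begin{equation}\label{eqZ}
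\tau_z(y)=0\ \text{ for all }z\in I_X\quad\Longrightarrow\quad y\in Z_X .
\end{equation}

Let $X\in V_\Gamma$. The values $\kappa(u)$ with some $u_l\in I_X$ vanish at
$X$. By \eqref{eqtrace} they span a submodule of $M$, and this submodule
contains $\tau_zM$ for every $z\in I_X$. By \eqref{eqZ} and the
Nullstellensatz, the value $m(X)$ of $m\in M$ therefore depends only on the
classes of $m$ modulo $\m_y^kM$, $y\in Z_X$, for some $k$. So for a section
$\sigma$ of $M\an$ near $Z_X$ we may define
\[
\sigma(X)=m(X),
\]
where $m\in M$ agrees with $\sigma$ to high order at each point of $Z_X$. This
value is zero if $X\in V_{\Gamma'}$.

\begin{lemma}\label{lemdown}
A section $\sigma$ of $M\an$ over $Q(\om)$ is determined by its values on
$V_\Gamma\cap\om$. If $g\in\cO(\om)$ vanishes on $V_{\Gamma'}\cap\om$, then
$[g]$ is a section of $M\an$, and $[g](X)=g(X)$ for all $X\in V_\Gamma\cap\om$.
\end{lemma}

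\begin{proof}
Suppose all the values of $\sigma$ are zero. Fix $y$ and $k$, and choose
$m\in M$ that agrees with $\sigma$ to high order on $Z_y$. Then
$m(b_{y,k})=0$, so $\sigma_y\in\m_y^kN\an_y$. As $k$ is arbitrary,
$\sigma_y=0$.

Now take $g$ as in the statement. We claim that for each $X_0\in\om$ there is
$p\in\Gamma'\cap\pd$ with $p(X_0)=g(X_0)$. Let $X_1$ be the regular
representation of $\pd/(I_{X_0}+\Gamma'\cap\pd)$. It lies in
$V_{\Gamma'}\cap\om$. A polynomial that agrees with $g$ at $X_0\oplus X_1$
vanishes at $X_1$, so it belongs to $I_{X_0}+\Gamma'\cap\pd$. This proves the
claim.

Let $X\in V_\Gamma\cap\om$, let $Z\subset Q(\om)$ be finite, and take for
$X_0$ the direct sum of $X$ and the regular representations of the $b_{y,k}$,
$y\in Z$. By Lemma~\ref{lemtest}, $[g]_y-p\in\m_y^kN\an_y$ for $y\in Z$. By
Krull's theorem, $[g]$ is a section of $M\an$. Take $Z=Z_X$ and $k$ large. By
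the Artin--Rees lemma, $[g]$ and $p$ then agree to high order on $Z_X$ as
sections of $M\an$. Hence $[g](X)=p(X)=g(X)$.
\end{proof}

By Lemma~\ref{lempoly}, this applies to $g=\kappa(u)$ whenever $\kappa\in\cK$
and $u_l\in\cO(\om)$. The next lemma goes in the opposite direction. It turns
a holomorphic function of traces into a function that respects direct sums.

\begin{lemma}\label{lemup}
Let $\kappa\in\cK$, $u_l\in\cO(\om)$ and $\sigma=[\kappa(u)]$. Let
$X_0\in\om$, and let $h$ be holomorphic near $Z_{X_0}$ in $Q$. Then there are
a full neighborhood $\om'\subseteq\om$ of $X_0$ and a function $g\in\cO(\om')$
such that $g(X)=(h\sigma)(X)$ for all $X\in V_\Gamma\cap\om'$. Moreover, $g$
vanishes wherever one of the $u_l$ does.
\end{lemma}

\begin{proof}
The ideal $I_{X_0}$ has finite codimension, so it has finitely many generators
$q_i$. Fix $\rho>\max_j\|X_0^j\|$, and put
\[
G_\ep=\{X:\ \|X^j\|<\rho,\ \|q_i(X)\|<\ep\ \text{ for all }i,j\},\qquad
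\|z\|_\ep=\sup_{G_\ep}\|z(X)\| .
\]
The sets
\[
Z_\ep=\{y\in Q:\ |\tau_z(y)|\le t\|z\|_\ep\ \text{ for all }z\in\pd\}
\]
are compact and decrease with $\ep$. For $z\in I_{X_0}$ we have
$\|z\|_\ep\to0$, so by \eqref{eqZ} their intersection lies in $Z_{X_0}$.

Embed $Q$ in an affine space by generators of $\cC$. The finite set $Z_{X_0}$
has a neighborhood $W$ in that space on which $h$ extends to a locally uniform
limit of polynomials $h_\nu$. Fix $\ep$ so that $Z_\ep\subset W$, and let
$\om'=\om\cap\widetilde G_\ep$. Then $Q(\om')\subseteq Z_\ep$. If $Z_\ep$ is
empty, take $g=0$.

For $v=(v_1,\dots,v_t)$ with $v_l\in\pd$, write
\[
\kappa_v=\kappa(v_1u_1,\dots,v_tu_t,u_{t+1},\dots)\in\cO(\om).
\]
Let $M'$ be the span of the sections $[\kappa_v]$. For $m\in M'$, let $|m|$ be
the infimum of $\sum_i\prod_l\|v^i_l\|_\ep$ over all representations
$m=\sum_i[\kappa_{v^i}]$. By \eqref{eqtrace}, $M'$ is a $\cC$-module and
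\[
|\tau_zm|\le t\,\|z\|_\ep\,|m| .
\]
So $\cC$ acts on $M'$ by bounded operators. Its completion in the operator
seminorm is a commutative Banach algebra, and every character of that algebra
is evaluation at a point of $Z_\ep$. By continuity of the holomorphic
functional calculus, the $h_\nu$ converge in this algebra. Hence $h_\nu\sigma$
is a Cauchy sequence in $M'$.

Pass to a subsequence with $|(h_{\nu+1}-h_\nu)\sigma|<2^{-\nu}$. Representing
$h_1\sigma$ and these differences as above, we obtain a series
\[
g=\sum_i\kappa_{v^i},\qquad\sum_i\prod_l\|v^i_l\|_\ep<\infty ,
\]
whose partial sums include functions with sections $h_\nu\sigma$ for every
$\nu$. Near each point of $\om'$, the $u_l$ are bounded, and every polynomial
$v$ is bounded by a fixed multiple of $\|v\|_\ep$. So the series converges in
$\cO(\om')$. Each term vanishes wherever one of the $u_l$ does. For
$X\in V_\Gamma\cap\om'$, Lemma~\ref{lemdown} gives
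$g(X)=\lim(h_\nu\sigma)(X)$. This limit is $(h\sigma)(X)$, because
$h_\nu\to h$ with all derivatives on $Z_X$.
\end{proof}

Now let $V$ be a submanifold of a full set $U$. Let $\cI_\Gamma$ be the
quotient of $\cI_V$ by the subsheaf of functions that vanish on $V_\Gamma$.
Thus a section of $\cI_\Gamma$ over a full set $\om$ is a function on
$V_\Gamma\cap\om$ that, near each point of $\om$, extends to a section of
$\cI_V$. Let $\iota:Q\to\md$ send each class to a semisimple representative.
It is continuous, since $\iota^{-1}(\om)=Q(\om)$.

\begin{prop}\label{proplayer}
There is a coherent subsheaf $\cM_\Gamma$ of $M\an$ on $Q(U)$ for which
evaluation of sections gives an exact sequence
\[
0\longrightarrow\iota_*\cM_\Gamma\longrightarrow\cI_\Gamma
\longrightarrow\cI_{\Gamma'}\longrightarrow0 .
\]
If $V$ is empty, then $\cM_\Gamma=M\an$.
\end{prop}

\begin{proof}
Let $\om$ be a full set in which $V$ is the zero set of $\cI_V(\om)$. Let
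$\cM^\om$ be the subsheaf of $M\an$ on $Q(\om)$ generated by the sections
$[\kappa(u)]$, where $\kappa\in\cK$, all the $u_l$ are in $\cO(\om)$, and at
least one is in $\cI_V(\om)$. Being generated by a family of sections of a
coherent sheaf, it is coherent.

\emph{Claim.} Let $\om'\subseteq\om$ be full. A section $\sigma$ of $M\an$
over $Q(\om')$ that vanishes on $V\cap V_\Gamma\cap\om'$ is a section of
$\cM^\om$.

Fix $y\in Q(\om')$. Suppose first that some composition factor of $y$ is not
in $V$. The values of $\cI_V(\om)$ at $y$ form a non-zero ideal in a
semisimple algebra, so $\tau_z(y)\ne0$ for some $z\in\cI_V(\om)$. Then
\eqref{eqtrace} shows that $\cM^\om_y=M\an_y$.

Suppose now that every factor of $y$ is in $V$. Fix $k$, and put $B=B_{y,k}$
and $b=b_{y,k}$. The ideal $\n=\{g(b):g\in\cI_V(\om)\}$ annihilates every
simple $B$-module, so it is nilpotent. The image of $b$ in $(B/\n)^d$ lies in
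$V$. As $V$ is a submanifold, some $b'\equiv b$ modulo $\n$ lies in $V$. The
tuple $b'$ has the same composition factors as $b$, and $B$ satisfies
$\Gamma$, so $b'$ lies in $V\cap V_\Gamma\cap\om'$.

Choose $m=\sum_i\kappa_i(u^i)\in M$, with polynomial arguments, that agrees
with $\sigma$ to high order on $Z_y$. Then $m(b')=0$. Choose
$g^i_l\in\cI_V(\om)$ with $u^i_l(b')=u^i_l(b)+g^i_l(b)$, and put
\[
g=\sum_i\kappa_i(u^i+g^i).
\]
Then $g(b)=m(b')=0$, so $[g]_y\in\m_y^kN\an_y$ by Lemma~\ref{lemtest}. By
multilinearity, $[g]-m$ is a section of $\cM^\om$. Hence
$\sigma_y\in\cM^\om_y+\m_y^kN\an_y$. As $k$ is arbitrary, the claim follows.

The claim shows that $\cM^{\om'}$ is the restriction of $\cM^\om$. So these
sheaves glue to a coherent sheaf $\cM_\Gamma$ on $Q(U)$.

A section of $\cM_\Gamma$ is, near any $Z_{X_0}$, a finite sum of terms
$h[\kappa(u)]$ with some $u_l$ vanishing on $V$. By Lemma~\ref{lemup}, its
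values form a section of $\cI_\Gamma$, and this section vanishes on
$V_{\Gamma'}$. Conversely, a section of $\cI_\Gamma$ that vanishes on
$V_{\Gamma'}$ is given locally by functions $g$ in $\cI_V$ that vanish on
$V_{\Gamma'}$. By Lemma~\ref{lemdown} and the claim, the $[g]$ are sections of
$\cM_\Gamma$ with the same values. Sections are determined by their values, so
they glue, and the first map in the sequence is injective. The last map is
onto by definition.
\end{proof}

\section{Proof of Theorems~\ref{thmB} and~\ref{thmext}}\label{secB}

In this section $\om$ denotes an arbitrary Stein full subset of $U$. These
sets form a basis, by Lemma~\ref{lembasis}, and finite intersections of them
are again Stein. Each $Q_t(\om)$ is a Stein space. So, by the classical
Theorem~B, $\iota_*$ is exact on coherent sheaves $\mathcal G$ on $Q_t(U)$,
the higher direct images of $\mathcal G$ vanish, and
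\begin{equation}\label{eqclassical}
H^q(\om,\iota_*\mathcal G)=H^q(Q_t(\om),\mathcal G)=0,\qquad q\ge1 .
\end{equation}

\begin{lemma}\label{lempair}
Let $\Gamma\subseteq\Delta$ be admissible T-ideals, and let
$\mathcal J_{\Gamma,\Delta}$ be the kernel of $\cI_\Gamma\to\cI_\Delta$. Then
$H^q(\om,\mathcal J_{\Gamma,\Delta})=0$ for all $q\ge1$.
\end{lemma}

\begin{proof}
We use induction on $\ind\Gamma$. If $\Gamma=\F$, the sheaf is zero.
Otherwise let $(t,s)=\ind\Gamma\ge\ind\Delta$, and choose $\mu$ large enough
for both ideals. Let $\Gamma'$ and $\Delta'$ be obtained by adjoining
$\cK(t,s,\mu)$.

If $\ind\Delta<(t,s)$, then $\Delta'=\Delta$, and we put $\cM_\Delta=0$. If
$\ind\Delta=(t,s)$, then the layer of $\Gamma$ maps onto the layer of
$\Delta$. This map is $\cC$-linear by \eqref{eqtrace}, and it respects
evaluation at points of $V_\Delta$. So by Lemma~\ref{lemdown} it takes the
generators $[\kappa(u)]$ of $\cM_\Gamma$ to those of $\cM_\Delta$.

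In both cases $\cM_\Gamma\to\cM_\Delta$ is onto, with a coherent kernel
$\mathcal G$, and it is compatible with the sequences of
Proposition~\ref{proplayer}. The snake lemma gives an exact sequence
\[
0\longrightarrow\iota_*\mathcal G\longrightarrow\mathcal J_{\Gamma,\Delta}
\longrightarrow\mathcal J_{\Gamma',\Delta'}\longrightarrow0 .
\]
Now use \eqref{eqclassical}, \eqref{eqdown} and the inductive hypothesis.
\end{proof}

\noindent{\sc Proof of Theorem~\ref{thmB}:}
Write $\cI_n$ for $\cI_\Gamma$ when $\Gamma=\Id(\M_n)$. Lemma~\ref{lempair},
with $\Delta=\F$, shows that $H^q(\om,\cI_n)=0$ for $q\ge1$. With $q=1$, the
lemma also shows that $\cI_{n+1}(\om)\to\cI_n(\om)$ is onto. A compatible
sequence of sections of the $\cI_n$ defines a function on all of $\om$. This
function is holomorphic on each level, respects direct sums and similarities,
and vanishes on $V$. Therefore
\[
\cI_V(\om)=\varprojlim\cI_n(\om).
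\]

Take any cover of $\om$ by Stein full sets. By Leray's theorem, its augmented
\v Cech complex with coefficients in $\cI_n$ is exact. These complexes form an
inverse sequence with surjective maps, so their limit is exact. This limit is
the augmented \v Cech complex with coefficients in $\cI_V$. By Cartan's
criterion \cite[II.5.9.2]{god}, $H^q(\om,\cI_V)=0$ for $q\ge1$. The last
assertion of the theorem follows because the first \v Cech group of any open
cover embeds in $H^1$. \qed

\medskip
\noindent{\sc Proof of Theorem~\ref{thmext}:}
By Lemma~\ref{lemaway}, a holomorphic function on $V$ is a section of
$\cO/\cI_V$ over $U$. It lifts to $\cO(U)$ because $H^1(U,\cI_V)=0$. \qed

\medskip
When $V$ is empty, write $\cO_\Gamma$ for $\cI_\Gamma$. The argument has also
shown that, for Stein $U$ and admissible $\Gamma$,
\begin{equation}\label{eqonto}
\cO(U)\longrightarrow\cO_\Gamma(U)\quad\text{is onto.}
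\end{equation}
So Theorem~\ref{thmext} holds also for the subvarieties $V_\Gamma\cap U$, such
as the commuting tuples in $U$, although these are in general singular.

\section{Proof of Theorems~\ref{thmow} and~\ref{thmrunge}}\label{secapprox}

Let $U$ be Stein. By \eqref{eqonto}, $\cO_\Gamma(U)$ is the quotient of
$\cO(U)$ by a closed ideal, and we give it the quotient Fr\'echet topology. By
Proposition~\ref{proplayer}, the kernel of $\cO_\Gamma(U)\to\cO_{\Gamma'}(U)$
is $M\an(Q(U))$. Let $m_1,\dots,m_k$ generate $M$. As $Q(U)$ is Stein, this
kernel is the range of the map
\[
\Theta:\cO(Q(U))^k\to\cO_\Gamma(U),\qquad\Theta(h)=\sum h_im_i .
\]
The value of $\Theta(h)$ at a point depends on finitely many derivatives of
$h$ at finitely many points. So $\Theta$ is continuous, by the closed graph
theorem.

\begin{lemma}\label{lemchar}
Let $U$ be Stein, and let $\psi:\cO(U)\to\M_m$ be a continuous homomorphism
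for which the tuple $Y=(\psi(x^1),\dots,\psi(x^d))$ is simple. Then $Y\in U$.
\end{lemma}

\begin{proof}
By continuity, $\psi$ factors through $\cO_\Gamma(U)$ for some
$\Gamma=\Id(\M_n)$. Among the admissible $\Gamma$ with this property, choose
one of least index. Then $\Gamma\ne\F$, and by \eqref{eqdown} $\psi$ does not
vanish on the ideal $M\an(Q(U))$. As $\psi$ is onto $\M_m$, there is a
$\sigma_0$ in this ideal with $\psi(\sigma_0)=I$.

Put $\eta(h)=\psi(h\sigma_0)$ for $h\in\cO(Q(U))$. The product in the ideal is
the pointwise product of maps on $E$, so it is bilinear over $\cO(Q(U))$.
Hence, for every $\sigma$ in the ideal,
\[
\eta(h)\psi(\sigma)=\psi(h\sigma)=\psi(\sigma)\eta(h).
\]
So $\eta$ is scalar-valued and multiplicative. It is continuous, by the closed
graph argument used for $\Theta$. A continuous character of the algebra of a
Stein space is evaluation at a point; call this point $y\in Q(U)$. Multiply
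\eqref{eqch} by $\sigma_0$ and apply $\psi$. For $z\in I_y$ this gives
$z(Y)^{t(s+1)}=0$. By \eqref{eqnil}, $Y$ is a composition factor of $y$, and
so $Y\in U$.
\end{proof}

\noindent{\sc Proof of Theorem~\ref{thmrunge}:}
Let $\mathcal A$ be $\cO(U')$. When $U'=\md$, we also allow $\mathcal A=\pd$.

(Sufficiency.) Suppose each $U_n$ is Runge in $U'_n$. We show, by induction on
$\ind\Gamma$, that $\mathcal A$ has dense image in $\cO_\Gamma(U)$. There is
nothing to prove if $\Gamma=\F$.

Averaging over the unitary group shows that $\cO(Q(U'))$ is dense in
$\cO(Q(U))$. When $U'=\md$, it shows that $\cC$ is dense. If the $h_i$ belong
to $\cO(Q(U'))$, then $\Theta(h)$ is the image of an element of $\cO(U')$, by
\eqref{eqonto} for $U'$. If they belong to $\cC$, then $\Theta(h)$ is in $M$,
and so is the image of a free polynomial. As $\Theta$ is continuous, the
closure of the image of $\mathcal A$ contains the kernel of the open
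surjection $\cO_\Gamma(U)\to\cO_{\Gamma'}(U)$. By induction $\mathcal A$ is
dense in $\cO_{\Gamma'}(U)$, so it is dense in $\cO_\Gamma(U)$.

The supremum over a compact subset of the first $n$ levels of $U$ is a
continuous seminorm on $\cO_\Gamma(U)$ for $\Gamma=\Id(\M_n)$. Therefore
$\mathcal A$ is dense in $\cO(U)$.

(Necessity.) Suppose $\mathcal A$ is dense. Let $K\subset U_n$ be compact, and
let $X$ belong to its holomorphic hull in $U'_n$. If $Y$ is a composition
factor of $X$, written as a compression to an orthonormal basis, then
\[
\|g(Y)\|\le\|g(X)\|\le\|g\|_K,\qquad g\in\mathcal A .
\]
So evaluation at $Y$ extends to a continuous homomorphism on $\cO(U)$, and
$Y\in U$ by Lemma~\ref{lemchar}. Thus the hull of $K$ in $U'_n$ is a compact
subset of $U_n$, and $U_n$ is Runge in $U'_n$. \qed

\medskip
\noindent{\sc Proof of Theorem~\ref{thmow}:}
Restrict $f$ to the set $U'$ given by Lemma~\ref{lembasis}, and apply
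Theorem~\ref{thmrunge}. \qed

\section{Examples}\label{secex}

\begin{example}
Let $f$ be holomorphic on each level of $G_\delta$, and suppose it respects
direct sums and similarities. No boundedness is assumed. Then $f$ is a uniform
limit of free polynomials on every compact $K\subset G_\delta$.

Indeed, $f$ extends to $\widetilde G_\delta$, so by Theorem~\ref{thmow} it
suffices to check that every simple $Y\in\widehat K$ lies in
$\widetilde G_\delta$. The entries of $p(Y)$ have the form $\tr(pq)(Y)$ for
fixed polynomials $q$, so $p\mapsto p(Y)$ is bounded for $\|\cdot\|_K$. A
bounded homomorphism into a matrix algebra is completely bounded, and hence
similar to a completely contractive one \cite{pau}. So $Y$ is similar to a
tuple $Y'$ with $\|\delta(Y')\|\le\max_K\|\delta\|<1$.
\end{example}

\begin{example}\label{exsub}
Let $V$ be the zero set of $g\in\cO(U)^k$, and suppose that
$Dg(X):\M_n^d\to\M_n^k$ is onto for every $n$ and every $X\in V_n$. Then $V$
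is a submanifold.

By induction along a composition series, it suffices to check the lifting
property when $\n$ is a simple $B$-bimodule with $\n^2=0$. Then
$\n\cong{\rm Hom}(Y,X)$ for simple modules $X,Y$ of $B/\n$, and these lie in
$V$. For $\nu\in\n^d$, the difference $g(b+\nu)-g(b)$ is the upper right
corner of
\[
g\begin{pmatrix}X&\nu\\0&Y\end{pmatrix}.
\]
This is clear for polynomials, and so holds for $g$ by Lemma~\ref{lempoly}.
The corner is the corresponding block of $Dg(X\oplus Y)$ applied to $\nu$, so
it takes every value in $\n^k$. As $g(b)\in\n^k$, we can solve $g(b+\nu)=0$.
\end{example}

\noindent{\sc Proof of Theorem~\ref{thmcounter}:}
Call the two variables $x$ and $y$. Choose a set $\Lambda$ of positive
integers that contains arbitrarily long intervals and has infinite complement,
and let
\[
V=\{(X,Y):\ YX^nY=0\ \text{ for all }n\in\Lambda\}.
\]
For fixed $(X,Y)$, the sequence $YX^nY$ satisfies a linear recurrence. So at
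each point of $V$ it vanishes for all large $n$, and we may define
\[
f(X,Y)=\sum_{n\notin\Lambda}YX^nY .
\]

Fix $(X_0,Y_0)\in V$, and let $q$ be the characteristic polynomial of
$X_0\oplus0$. For small $\ep$, the component of $\{|q|<2\ep\}$ that contains
$0$ lies in the unit disk. Let $\phi(\zeta)=\sum_{n\notin\Lambda}\zeta^n$ on
this component, and $\phi=0$ on the others. For large $\rho$, the set
\[
G_\delta=\{(X,Y):\ \|q(X)\|<\ep,\ \|X\|<\rho,\ \|Y\|<\rho\}
\]
contains $(X_0,Y_0)$. On it, the resolvent
\[
(\zeta-X)^{-1}=(q(\zeta)-q(X))^{-1}\,\frac{q(\zeta)-q(X)}{\zeta-X}
\]
is uniformly bounded for $|q(\zeta)|=3\ep/2$. So $Y\phi(X)Y$ is bounded on
$G_\delta$, and it belongs to $\cO(\widetilde G_\delta)$.

At a point of $V\cap\widetilde G_\delta$, write $\phi(X)=p(X)$, where the
polynomial $p$ agrees with $\phi$ to high order at $0$. Then
$Y\phi(X)Y=Yp(X)Y=f(X,Y)$. So $f$ is holomorphic on $V$, and has bounded local
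extensions.

Suppose $F\in\cO(\M^{[2]})$ extends $f$. By Theorem~\ref{thmrunge}, $F$ is a
limit of free polynomials $p_\nu$. Let $c_{\nu,n}$ be the coefficient of
$yx^ny$ in $p_\nu$. For $n\notin\Lambda$, take the quotient of the free
algebra by all the words that are not subwords of $yx^ny$. Its generators lie
in $V$, and the value of $f$ there is $yx^ny$. Hence $c_{\nu,n}\to1$ for every
$n\notin\Lambda$.

On the other hand, let
\[
X=\begin{pmatrix}0&0&0\\0&\zeta&0\\0&0&0\end{pmatrix},\qquad
Y=\begin{pmatrix}0&1&0\\0&0&1\\0&0&0\end{pmatrix}.
\]
The $(1,3)$ entry of $p_\nu(X,Y)$ is $\sum_nc_{\nu,n}\zeta^n$, and these
polynomials converge locally uniformly on $\C$. Their limit is an entire
function with infinitely many Taylor coefficients equal to $1$. This is
impossible. \qed

\end{document}
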